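# Abstract Voronoi Diagrams in Optimal Deterministic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that constructs the abstract Voronoi diagram of $n$ sites in $O(n\log n)$ time and $O(n)$ space. It works for every admissible system of bisectors, and it accesses the geometry only through a test on five sites. In this generality the bound has been known since the early 1990s, but only in expectation. Klein's deterministic algorithm needs the additional hypothesis that the sites can be split acyclically. We also show that merging two abstract Voronoi diagrams takes $\Theta(n\log n)$ time, so that hypothesis cannot be removed by a faster general merge procedure.

*Keywords:* Computational geometry, Abstract Voronoi diagrams, Derandomization, Planar separators

## 1. Introduction

An abstract Voronoi diagram is a subdivision of the plane defined by bisecting curves, with no reference to distances or to the positions of the sites. Klein [17] introduced these diagrams so that one algorithm could serve many kinds of sites and metrics. They cover, for example, disjoint segments, disks and smooth convex objects. They can be built in $O(n\log n)$ expected time [20, 24]. Klein's own algorithm is deterministic and takes $O(n\log n)$ time, but it must be given a way to split the sites recursively so that the boundary between the two halves contains no closed curve. The axioms do not supply such a split. Whether every abstract Voronoi diagram can be built deterministically in $O(n\log n)$ time has, to our knowledge, remained open. We prove the following.

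**Theorem 1.1 (Main Results).** *Let $S$ be a set of $n$ sites with an admissible bisector system, accessed through the basic operation of Section 2.*

1. *The diagram of $S$ can be computed deterministically in $O(n\log n)$ time and $O(n)$ space.*
2. *Computing it from the diagrams of two complementary subsets of $S$ takes $\Theta(n\log n)$ time in the worst case.*

The lower bound in part 2 shows that part 1 is optimal. For systems in general position, the basic operation is exactly the one used by the randomized algorithm of Klein, Mehlhorn and Meiser [20]. For degenerate systems we also require it to report ties. The only deterministic bound we know of for all admissible systems in this model is the $O(n^2)$ obtained by inserting the sites one at a time.

**Overview.** A two-way merge may cost $\Theta(n\log n)$, so we merge polynomially many diagrams at once for the same price. Call two sites *independent* over a set $R$ if the regions that they would receive when added separately to $R$ are disjoint. A sequence of $O(\log n)$ batches of independent sites can be inserted in $O(n\log n)$ time, and any known diagram can be taken apart into such batches.

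We find a small sample $R$, a small exceptional set $X$, and parts of size at most $n^{1-\delta}$, such that sites in different parts are independent over $R$. The diagram of each part is computed recursively, ignoring all other sites. These diagrams overlap in the plane, but we never compute their intersections. Once $R$ is in place, the $j$th batches of all the parts together form a single batch. The main difficulty is to find $R$ in $O(n\log n)$ time. We do this by compressing $S$ to a small weighted set, on which a random sample can be derandomized by brute force.

**Related Work.** Mehlhorn, Meiser and Ó'Dúnlaing [24] gave the first randomized algorithm for abstract diagrams. Klein, Mehlhorn and Meiser [20] reduced all of its geometry to one operation on five sites, and Klein, Langetepe and Nilforoushan [18] weakened the axioms. Klein's deterministic bound is sometimes quoted without its splitting hypothesis; see [20, 24] for the difference in scope. Optimal deterministic algorithms are known for particular families, including weighted points and segments [13], segments and circular arcs [26], and points under nice metrics [11]. Certain tree-like abstract diagrams can be built in linear time [19] or expected linear time [14]. Euclidean diagrams of points can be merged in linear time [3, 5, 15], in contrast with part 2 of Theorem 1.1.

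The optimal derandomizations for convex hulls and lower envelopes [4, 6] cut space into simplices or prisms. The basic operation offers no such decomposition, and it cannot test an arbitrary point against a bisector. We nevertheless use several ideas from that setting. Our hierarchy follows Kirkpatrick and Dobkin [12, 16], and Snoeyink and van Kreveld [25] rebuilt Delaunay triangulations from batches of independent sites. Separators were applied to the subdivision of a sample in [4, 9]. Our compression step resembles Matoušek's partitions for shallow ranges [23], and our sampling step follows Clarkson and Shor [10] and Chazelle and Friedman [7].

## 2. Preliminary Terms

**Bisector systems.** Each pair of sites $p,q\in S$ has a *bisector* $J(p,q)$, which divides the plane into two open sides $D(p,q)$ and $D(q,p)$. For $p\in R\subseteq S$, let $\mathrm{VR}(p,R)=\bigcap_{q\in R-p}D(p,q)$. We use the standard axioms, as in [1, 2, 14]. The system is *admissible* if the following hold for every nonempty $R\subseteq S$.

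- **(A1)** Every region $\mathrm{VR}(p,R)$ is nonempty and connected.
- **(A2)** The closures of these regions cover the plane.
- **(A3)** On the sphere, each bisector together with the north pole is a Jordan curve.
- **(A4)** Any two bisectors have finitely many common points in the plane, and cross at each of them.

The bisectors form a finite plane graph, so in topological arguments we may treat them as polygonal.

**The order at a point.** We say that $p$ *precedes* $q$ at $x$, written $p\prec_x q$, if $x\in D(p,q)$. The two sites *tie* at the points of $J(p,q)$.

It is well known that $\prec_x$ is a linear order with ties. At a point on no bisector this follows from (A2) applied to triples. In general, suppose that $p\prec_x q$ and that $q$ precedes or ties with $r$ at $x$. Near $x$, every point of $D(q,r)$ that lies on no bisector is in $D(p,r)$. This excludes $r\prec_x p$. It also excludes a tie between $p$ and $r$, since $J(p,r)$ would then enter $D(q,r)$ near $x$, by (A4) if $x\in J(q,r)$. Hence $p\prec_x r$.

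Where three sites tie, their bisectors cut a neighborhood into six wedges, one for each order of the three sites.

**The site at infinity.** Outside a large disk, choose polar coordinates $(\rho,\theta)$, $\rho\ge1$, in which every bisector consists of two rays. There the order depends only on $\theta$. Choose continuous functions $g_p(\theta)\in(1,2)$ such that $g_p(\theta)>g_q(\theta)$ exactly when $p$ precedes $q$. Add a site $\infty$, and let $D(p,\infty)$ be the inside of the curve $\rho=g_p(\theta)$. The order at each point extends to this site. For $R\subseteq S$ and any site $s$, put
$$F_R(s)=\{x:\ s\prec_x p\text{ for all }p\in (R\cup\{\infty\})-s\}.$$
For $s\ne\infty$ this is $\mathrm{VR}(s,R+s)$ with its unbounded ends cut off, so it is connected.

For $|R|\ge2$, the *diagram* $V(R)$ is the complement on the sphere of the regions $F_R(p)$, $p\in R\cup\{\infty\}$. We store it as a plane graph whose faces are labeled by sites. The face of $\infty$ records the cyclic order of the unbounded edges.

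**Assumptions.** Until Section 6 we assume *general position*: no four sites tie at a point of the plane. Under this assumption we do not need the regions to be nonempty, and we allow empty ones. A site of $R$ is *visible* if its region is nonempty. Deleting invisible sites changes neither $V(R)$ nor any set $F_R(s)$.

**Lemma 2.1 (Shape of a diagram).** *$V(R)$ is a connected cubic graph with fewer than $2|R|$ vertices and $3|R|$ edges. Each face is a disk bounded by a simple cycle. Three sites tie at no more than two points, and their cyclic orders at two such points are opposite.*

*Proof.* The complement of $F_R(p)$, for $p\neq\infty$, is a union of connected closed sets containing the pole. So a nonempty $F_R(p)$ is an open disk, and $F_R(\infty)$ is one by construction. Hence the graph is connected. It has vertices because the first site in the order changes with $\theta$, and it is cubic by general position. Every edge separates two different faces. Thus there is no bridge, and the face boundaries are simple cycles. The counts follow from Euler's formula.

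Two tie points of three sites can be joined by three disjoint arcs, one through each region of the diagram of those sites. Such arcs leave their two ends in opposite cyclic orders. ∎

A vertex is therefore named by a cyclically ordered triple of sites, and an edge is named by its two ends.

**The basic operation.** Let $e$ be an edge of $V(R)$ between the faces of $p$ and $q$. It is also an edge of the diagram of the at most four sites in its name. Given this name and a further site $s$, the *basic operation* [20] reports the shape of the part of $e$ on which $s$ precedes $p$ and $q$. By Lemma 3.1 below there are six possible answers: nothing, all of $e$, an interval at the first end, an interval at the second end, an interval at each end, or one interior interval. The operation takes unit time. All other computation is on a RAM with words of $O(\log n)$ bits.

## 3. Zones and independent sites

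The *zone* of a site $s\notin R$ is $Z_R(s)=V(R)\cap F_R(s)$. Its *size* is one plus the number of vertices it contains. Its boundary points in $V(R)$, which we call its *leaves*, are the points where $s$ ties with the two sites of an edge. The next lemma is essentially from [20]. We include a proof that allows empty regions.

**Lemma 3.1 (Inserting one site).** *The zone $Z=Z_R(s)$ is connected, and it is empty only if $F_R(s)$ is empty. The diagram $V(R+s)$ is obtained as follows. For each maximal arc of a face boundary that lies in $Z$ and is not the whole boundary, join the two ends of the arc by a new edge across that face. Then delete $Z$.*

*Proof.* Suppose that $F=F_R(s)$ is nonempty. The vertices of this face of $V(R+s)$ are exactly the leaves of $Z$, so $Z\neq\emptyset$.

Consider an edge of $F$ with ends $a,b$, shared with the site $p$. It cuts the disk $F_R(p)$ into two sides. The connected set $F_{R+s}(p)$ lies on one side, so the other side is contained in $F$. The boundary arc of $F_R(p)$ from $a$ to $b$ on that other side lies in $Z$, since a leaf inside this arc would have points of $F_{R+s}(p)$ next to it. Thus consecutive leaves around $F$ are joined within $Z$. Every component of $Z$ has a leaf, because $V(R)$ is connected. So $Z$ is connected. The same correspondence between edges of $F$ and boundary arcs gives the update rule. ∎

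Given one edge that meets a zone, we can therefore trace the zone and insert its site in time proportional to the size of the zone. In particular, $V(R)$ can be built in $O(|R|^2)$ time.

**Lenses.** A nonempty zone that contains no vertex is an interior interval of one edge. We call it a *lens*. Orient each edge, and call the first end of a lens its *start*. If $s$ and $t$ have lenses on the same edge, the part of that edge before the start of $s$ is an edge of $V(R+s)$ with a known name. One basic operation on that edge and $t$ tells us which lens starts first. The same operation tests whether the zone of any given site contains the start of $s$.

**Independence.** Sites $s,t\notin R$ are *independent over $R$* if $F_R(s)\cap F_R(t)=\emptyset$. A set is independent if its members are pairwise independent. Two properties follow from the definition.

- **(I1)** Sites that are independent over $R$ remain independent when other sites are added to $R$.
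- **(I2)** If $s$ and $t$ are independent over $R$, then inserting $s$ changes neither the region nor the zone of $t$.

Independence can be recognized on the graph $V(R)$ alone.

**Lemma 3.2 (Disjoint zones).** *If $Z_R(s)$ and $Z_R(t)$ are disjoint, then $s$ and $t$ are independent over $R$.*

*Proof.* By general position the two zones have no common leaf, so their closures are disjoint. Suppose that $x\in F_R(s)\cap F_R(t)$. Then $x$ lies inside some face $F_R(p)$. Walk from $x$ within $F_R(s)$ until $V(R)$ is first reached, and do the same within $F_R(t)$. The two walks contain an arc $\gamma\subseteq F_R(s)\cup F_R(t)$ that crosses the face from a point of $Z_R(s)$ to a point of $Z_R(t)$.

The ends of $\gamma$ divide the boundary of the face into two arcs. Each arc is connected and meets both closed zones, so each contains a point outside both. Near that point the face contains points of $F_{R+s+t}(p)$. This connected set thus lies on both sides of $\gamma$ and avoids $\gamma$, a contradiction. ∎

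## 4. Merging diagrams

We first take a known diagram apart into independent batches. This gives both a search structure and an insertion order.

**Procedure.** Start with the visible sites of $R$. Call two faces *close* if some edge has an end on each of them. While the current set has $m\ge3$ sites, delete $\lceil m/46\rceil$ of them whose faces have at most $11$ edges and are pairwise not close. List the resulting sets in increasing order as $R_0\subset\dots\subset R_L$, so that $|R_0|=2$, and put $I_j=R_j\setminus R_{j-1}$.

**Lemma 4.1 (The hierarchy).** *Given $V(R)$, all the diagrams $V(R_j)$ can be computed in $O(|R|)$ time, and $L=O(\log|R|)$. Each $I_j$ is independent over $R_{j-1}$. Each edge of $V(R_{j-1})$ meets the zone of at most one site of $I_j$.*

*Proof.* More than $m/2$ of the current sites have faces with at most $11$ edges. Such a face is close to at most $22$ others, so a greedy scan finds the required sites.

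Let $s$ be a site of the current set $R'$, and let $H\subseteq R'-s$ contain all neighbors of $s$ other than $\infty$. Then
$$F_H(s)=F_{R'}(s). \tag{1}$$
Indeed, the left side is connected, contains the right side, and avoids its boundary. Adjacent faces are close, so (1) shows that $F_{R_{j-1}}(s)$ is the face of $s$ in $V(R_j)$ for each $s\in I_j$. Hence $I_j$ is independent.

To delete $s$, take $H$ to be its neighbors in $R'$, with another site added if necessary to make $|H|\ge2$. Suppose that a region $F_{R'-s}(p)$ meets the face of $s$. This region is connected, and it also contains the nonempty set $F_{R'}(p)$. It therefore meets the boundary of the face of $s$, so $p$ is a neighbor of $s$. Thus $V(R'-s)$ and $V(H)$ agree inside that face. We build $V(H)$ in constant time, trace $Z_H(s)$, and substitute it for the face, matching leaves by name. The sizes of the sets decrease geometrically, which gives the bounds on the time and on $L$.

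Finally, suppose that an edge of $V(R_{j-1})$ meets the zones of two sites of $I_j$. Then two consecutive pieces along it belong to different sites. The gap between them is an edge of $V(R_j)$ with an end on each of their faces, so these faces are close, a contradiction. ∎

**Lemma 4.2 (Finding a zone).** *After $O(|R|)$ preprocessing of $V(R)$, we can find an edge that meets $Z_R(q)$, or report that this zone is empty, in $O(\log|R|)$ time for any $q\notin R$.*

*Proof.* Test the three edges of $V(R_0)$. Now suppose that we know an edge $e$ of $V(R_{j-1})$ that meets the zone of $q$. If no zone of $I_j$ meets $e$, then $e$ is an edge of $V(R_j)$, and we keep it. Otherwise exactly one site $s\in I_j$ has a zone that meets $e$. We then test the at most $22$ edges of $V(R_j)$ that have an end on the face $F$ of $s$. The pointers for both cases are stored during preprocessing.

We claim that one of these tests succeeds unless $F_{R_j}(q)$ is empty. Take $x\in e\cap F_{R_{j-1}}(q)$.

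- If $x\notin F$, then $x$ lies on a surviving part of $e$. This part is a tested edge, and $q$ precedes its sites at $x$.
- Suppose that $F_{R_{j-1}}(q)$ meets the boundary of $F$. At a common point, $s$ ties with a site that $q$ precedes. So an edge of $F$ meets $Z_{R_j}(q)$.
- In the remaining case, the connected set $F_{R_{j-1}}(q)$ lies inside $F$. Then $Z_{R_j}(q)$ is empty, and so is $F_{R_j}(q)$ by Lemma 3.1.

If all tests fail at some level, the region of $q$ is empty at that level and at every later one. ∎

**Layerings.** A *layering over $R$* is a sequence of disjoint sets $I_1,\dots,I_L\subseteq S\setminus R$ such that each $I_j$ is independent over $R\cup I_1\cup\dots\cup I_{j-1}$. Given $V(Q)$, Lemma 4.1 yields in linear time a layering of the visible sites of $Q$ with $O(\log|Q|)$ layers. Here the two sites at the bottom of the hierarchy form layers of their own. By (I1), this is a layering over *every* set disjoint from $Q$. The omitted sites are invisible in every superset of $Q$.

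**Lemma 4.3 (Inserting a layering).** *Given $V(R)$ and a layering over $R$ with $L$ layers, the diagram of all $N$ sites involved can be computed in $O(NL+N\log N)$ time and $O(N)$ space.*

*Proof.* To insert a layer $I$, preprocess the current diagram by Lemma 4.2, and find and trace the zone of each site of $I$. These zones are disjoint, so their total size is $O(N)$. Order their pieces along each edge: at most two pieces lie at the ends, and the others are lenses, which we sort. By (I2) we can now apply the update rule of Lemma 3.1 to all the zones simultaneously. The layer costs $O(N+|I|\log N)$ time. ∎

**Theorem 4.4 (Merging two diagrams).** *Let $P$ and $Q$ be disjoint, with $n$ sites in total. Given $V(P)$ and $V(Q)$, the diagram $V(P\cup Q)$ can be computed in $O(n\log n)$ time. Any algorithm needs $\Omega(n\log n)$ basic operations in the worst case.*

*Proof.* For the upper bound, insert a layering of $Q$ into $V(P)$.

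For the lower bound, use Euclidean distance. Take horizontal lines $\ell_0,\dots,\ell_m$, listed from bottom to top and spanning a strip of height $1$. Take points $s_1,\dots,s_m$ inside the strip, with consecutive abscissas increasing by more than $1$. The bisectors are lines and parabolas. Each region contains its site and the segment from any of its points to the nearest point of that site. For generic coordinates the system is therefore admissible and in general position.

Let $P=\{\ell_0,\ell_m,s_1,\dots,s_m\}$ and $Q=\{\ell_1,\dots,\ell_{m-1}\}$. In the presence of $\ell_0$ and $\ell_m$, the region of $s_i$ lies within distance $1/2$ of $s_i$. So $V(P)$ consists of the midline of the strip, interrupted by $m$ two-sided faces in the order $s_1,\dots,s_m$. Neither labeled graph $V(P)$ nor $V(Q)$ depends on the heights of the points. In $V(P\cup Q)$, however, the neighbors of $s_i$ are the two consecutive lines between which it lies. The same input thus has $m^m$ possible outputs. A basic operation has at most six outcomes, so some instance requires $m\log_6 m$ of them. ∎

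## 5. Splitting the sites

We now construct the partition for the multiway merge. Section 5.1 obtains it from a suitable sample, and Section 5.2 finds the sample. We use two published algorithms.

**Separators** (Lipton and Tarjan [21]). Given a planar graph with $\nu$ nodes and a number $\tau\ge1$, one can find in $O(\nu\log\nu)$ time a set of $O(\nu/\sqrt\tau)$ nodes whose removal leaves components with at most $\tau$ nodes each.

**Nets** (Matoušek [22], Chazelle and Matoušek [8]). Consider a family of subsets of an $N$-element set. Suppose that it has $O(|A|^3)$ distinct intersections with any subset $A$, and that they can be listed in $O(|A|^4)$ time. For any fixed $u\ge2$, one can compute deterministically in $O(N)$ time a set of $O(u\log u)$ elements that meets every member of size greater than $N/u$. The constant in the size bound does not depend on $u$.

### 5.1 The partition induced by a sample

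**Lemma 5.1 (Partition).** *Let $V(R)$ be given. Let $T$ be a set of $N$ further sites, each given with an edge that meets its zone. Let $k,\tau\ge1$ be integers, and suppose that every point of $V(R)$ lies in at most $k$ of these zones. Put $\nu=2|R|+N/k$. We can partition $T$ into sets $X,T_1,\dots,T_m$ such that*
$$|X|=O(k\nu/\sqrt\tau),\qquad |T_i|\le4\tau k,\qquad m=O(\nu),$$
*and sites in different sets $T_i$ are independent over $R$. The time is $O(\sigma+(N+\nu)\log\nu)$, where $\sigma$ is the total size of the zones.*

*Proof.* On each edge, mark the starts of the $k$th, $2k$th, … lenses. Repeated median finding does this in $O(N\log\nu)$ time, and it also determines between which marks every lens starts. Subdivide $V(R)$ at the marks. The resulting planar graph $G$ has at most $\nu$ nodes and maximum degree three. Each of its edges, taken with its first end but not its second, contains at most $k$ starts.

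Let $C$ be a separator of $G$ for the parameter $\tau$. Let $X$ be the set of sites whose zones contain a point of $C$. Then $|X|\le k|C|$. Every other zone, being connected, lies in one component of the point set $V(R)\setminus C$. Form one set $T_i$ for each component. Lemma 3.2 gives the required independence.

A component contains at most $\tau$ nodes of $G$ and the interiors of at most $3\tau$ edges. At most $\tau k$ of its zones contain a vertex, and at most $3\tau k$ are lenses. This bounds $|T_i|$. The number of components is at most the number of edges of $G$.

It remains to classify the sites. For a lens, we test the first point of $C$ after its start on the same edge of $V(R)$. For any other zone, we trace it and inspect its vertices and its fully covered edges. For each partly covered end of an edge, we test the point of $C$ nearest to that end. With pointers to these points stored in advance, the time for a site is proportional to the size of its zone. ∎

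### 5.2 Finding the sample

**Prefixes.** A *prefix* of $T\subseteq S$ is a set $K\subseteq T$ such that, at some point of the plane, all sites of $K$ precede all sites of $T\setminus K$. This is an open condition on the point, so the point may be chosen on no bisector. Hence the prefixes of a subset $A\subseteq T$ are exactly the intersections of $A$ with the prefixes of $T$.

For $R\subseteq T$ and any point $x$, the set
$$K_R(x)=\{s\in T\setminus R:\ x\in F_R(s)\}$$
is a prefix of $T$ that avoids $R$. Conversely, every prefix that avoids $R$ is contained in some $K_R(x)$. To see this, move its defining point along a ray into the central disk, where $\infty$ comes last.

A *tie point* of $A$ is a point $v$ at which three sites of $A\cup\{\infty\}$ tie. Write $A(v)$ for the set of sites of $A$ that precede these three at $v$. The tie points are the vertices of the diagrams of pairs and triples from $A$. So they and the sets $A(v)$ can be listed in $O(|A|^4)$ time.

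**Lemma 5.2 (Listing prefixes).** *A set $A$ has $O(|A|^3)$ prefixes, and they can be listed in $O(|A|^4)$ time.*

*Proof.* We claim that, apart from $\emptyset$ and $A$, the prefixes are exactly the sets formed from some $A(v)$ by adding some of the sites of $A$ that tie at $v$. Each such set is a prefix in one of the six wedges at $v$.

Conversely, let $K\ne\emptyset,A$ be a prefix. The points that define it form a nonempty open set that is not dense. Its boundary is therefore infinite, and contains a point $y$ that lies on just one bisector $J(p,q)$, where $p\in K$ and $q\in A\setminus K$. We may move $y$ along a ray into the central disk. The set $K$ consists of $p$ and the sites that precede $p$ at $y$. Follow $J(p,q)$ from $y$ to the first tie point $v$ of $A$ that involves $p$ and $q$. One exists because $J(p,q)$ crosses $J(p,\infty)$. Before $v$, no site changes its position relative to $p$. So $K$ has the stated form. Duplicates are removed by radix sort. ∎

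The net theorem therefore applies to prefixes. We use it only with a constant $u$.

**Lemma 5.3 (A split of constant degree).** *There is a constant $b$ with the following property. Given $T$ with $|T|=N>b$, we can find in $O(N)$ time disjoint subsets $R,X,T_1,\dots,T_m$ of $T$ such that $2\le|R|\le b$, $m\le b$, and $|X|,|T_i|\le N/4$. Every prefix of $T$ that avoids $R$ is contained in $X\cup T_i$ for some $i$.*

*Proof.* Let $R$ be a net for the prefixes with parameter $u$, enlarged to two sites if necessary. Every $K_R(x)$ has at most $k=\lceil N/u\rceil$ sites. Build $V(R)$, find all zones by brute force, and discard the sites whose zones are empty. Apply Lemma 5.1 with $\tau=\lceil\sqrt u\rceil$. For $N\ge u$ this gives
$$|X|=O(Nu^{-1/4}\log u),\qquad |T_i|=O(Nu^{-1/2}),\qquad m=O(u\log u).$$
Fix $u$ large enough that the first two bounds are at most $N/4$, and then fix $b\geq u$ to bound $|R|$ and $m$.

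The sites of a set $K_R(x)$ all have $x$ in their regions. None of them was discarded, and no two are independent. So they belong to $X$ and at most one $T_i$. ∎

Applying this split recursively gives a small weighted set that bounds the size of every prefix from above.

**Lemma 5.4 (Compression).** *For any integer $d\ge1$, we can compute in $O(nd)$ time a set $A\subseteq S$ of at most $(b+1)^{d+1}$ sites, with positive integer weights $w$ of total $W\le bnd$, such that every prefix $K$ of $S$ satisfies*
$$|K|\le w(K\cap A)+n/2^d. \tag{2}$$

*Proof.* We build a tree of subsets with root $S$, stopping at depth $d$. Consider a node $T$ of depth less than $d$. If $|T|\le b$, put $R_T=T$ and give the node no children. Otherwise apply Lemma 5.3, let $R_T$ be its set $R$, and make $X,T_1,\dots,T_m$ the children. In either case, put the sites of $R_T$ into $A$, each with weight $|T|$. The nodes of one depth are disjoint sets, so each depth contributes $O(n)$ time and at most $bn$ weight. The bound on $|A|$ follows from the degree of the tree.

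We show, working up from the leaves, that a node $T$ of depth $i$ satisfies
$$|K\cap T|\le w(K\cap T\cap A)+2^{i-d}|T|.$$
This is trivial if $i=d$. If $K$ meets $R_T$, the first term alone is at least $|T|$. If $K$ avoids $R_T=T$, the left side is zero. In the remaining case, $K\cap T$ is a prefix of $T$ that avoids $R_T$. It lies in two children of total size at most $|T|/2$, and we add their inequalities. At the root we obtain (2). ∎

**Lemma 5.5 (Sampling a weighted set).** *Let $A$ be a set of at least two sites with positive integer weights of total $W$, and let $1\le z\le W$ be an integer. In time polynomial in $|A|$ and $\log W$, we can find $R\subseteq A$ such that*

1. *$2\le|R|\le12z$;*
2. *$\sum_v w(A(v))\le160W$, where the sum is over the vertices of $V(R)$;*
3. *every prefix of $A$ that avoids $R$ has weight $O((W/z)\log|A|)$.*

*Proof.* Put $\lambda=z/W$. Always choose two fixed sites, and choose every other site $s$ independently with probability $\pi_s=\min\{1,\lambda w(s)\}$. Let $R$ be the chosen set. Then $\mathbb E|R|\le z+2\le3z$.

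For comparison, let $R'$ be a sample with the same two fixed sites and with all other probabilities halved. A tie point $v$ is a vertex of $V(R)$ exactly when its defining sites other than $\infty$ are chosen and no site of $A(v)$ is chosen. This has probability zero if $A(v)$ contains a site that is always chosen. Otherwise, the inequality $1-\pi\le(1-\pi/2)e^{-\pi/2}$ gives
$$\Pr[v\text{ is a vertex of }V(R)]\le 8\,e^{-\lambda w(A(v))/2}\Pr[v\text{ is a vertex of }V(R')].$$
We have $ye^{-\lambda y/2}\le1/\lambda$ for all $y\ge0$. The expected number of vertices of $V(R')$ is at most $2\,\mathbb E|R'|\le z+4\le5z$. So the sum $\Sigma$ in item 2 has expectation at most $(8/\lambda)\,5z=40W$.

Let $M=O(|A|^3)$ be the number of prefixes. Call a prefix *heavy* if its weight is at least $\lceil\log_2 4M\rceil/\lambda$. A heavy prefix avoids $R$ with probability at most $1/(4M)$. If $Y$ is the number of heavy prefixes that avoid $R$, then
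$$\Phi=\frac{|R|}{12z}+\frac{\Sigma}{160W}+Y$$
has expectation at most $3/4$. Any outcome with $\Phi<1$ satisfies all three requirements.

The variable $\Phi$ is a weighted sum of $O(|A|^3)$ indicators. Each indicator says that certain listed sites are chosen and certain others are not. Its conditional expectations can therefore be evaluated exactly in polynomial time. We decide the sites one at a time, never increasing the conditional expectation of $\Phi$. ∎

**Lemma 5.6 (The split).** *There is a constant $\delta>0$ such that, for all sufficiently large $n$, we can find in $O(n\log n)$ time disjoint sets $R,X,T_1,\dots,T_m\subseteq S$ and the diagram $V(R)$ with these properties:*

- *each of the sets has at most $n^{1-\delta}$ sites;*
- *sites in different sets $T_i$ are independent over $R$;*
- *every site in none of the sets is invisible in $S$.*

*Proof.* Put $d=\lfloor\varepsilon\log_2n\rfloor$ and $z=2^d$. Apply Lemma 5.4 and then Lemma 5.5. We have $|A|=O(n^{\varepsilon\log_2(b+1)})$ and $W=O(n\log n)$. Fix $\varepsilon>0$ so small that Lemma 5.5 and the quadratic construction of $V(R)$ both take $O(n)$ time.

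Consider the sets $K_R(x)$ within $S$. Each meets $A$ in a prefix that avoids $R$. By (2) and item 3 of Lemma 5.5, each has at most $k$ sites, for an integer $k=\Theta(n\log^2n/z)$. For a vertex $v$ of $V(R)$ we have $K_R(v)\cap A=A(v)$. So (2) and items 1 and 2 bound the total size of the zones by
$$n+\sum_v|K_R(v)|\le n+160W+24z\cdot\frac nz=O(n\log n).$$

Use Lemma 4.2 to find an edge of every zone, and discard the sites whose zones are empty. Apply Lemma 5.1 with $\tau=\lceil\sqrt z\rceil$. Here $\nu=O(z)$, so the time is $O(n\log n)$, and
$$|X|=O(nz^{-1/4}\log^2n),\qquad |T_i|=O(nz^{-1/2}\log^2n).$$
Since $z=\Theta(n^\varepsilon)$, we may take $\delta=\varepsilon/5$. ∎

### 5.3 The algorithm

**Procedure.** If $n$ is below a fixed constant, insert the sites one at a time. Otherwise:

1. Compute $R,X,T_1,\dots,T_m$ and $V(R)$ by Lemma 5.6.
2. Recursively compute $V(X)$ and each $V(T_i)$. From these diagrams obtain layerings by Lemma 4.1. A set with fewer than two sites needs no recursive call.
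3. For each $j$, let $I_j$ be the union of the $j$th layers of all the sets $T_i$. Append the layers of $X$ to the sequence $I_1,I_2,\dots$.
4. Insert this sequence into $V(R)$ by Lemma 4.3.

**Correctness.** Two sites of $I_j$ from the same $T_i$ are independent over the earlier layers of $T_i$. Two sites from different sets $T_i$ are independent over $R$. In both cases (I1) makes them independent over $R\cup I_1\cup\dots\cup I_{j-1}$. The layers of $X$ also remain valid by (I1). So step 3 produces a layering over $R$, with $O(\log n)$ layers. Every omitted site is invisible in some subset of $S$, and hence in $S$. The output is therefore $V(S)$.

**Running time.** Apart from the recursive calls, the procedure takes at most $cn\log n$ time for some constant $c$. The recursive sizes satisfy $\sum n_i\le n$ and $n_i\le n^{1-\delta}$. Thus $\sum n_i\log n_i\le(1-\delta)\,n\log n$, and by induction the total time is at most $(c/\delta)\,n\log n$, after enlarging $c$ to cover the base cases.

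Each call uses linear space, provided that we build the tree of Lemma 5.4 one depth at a time and trace the zones in Lemma 5.1 one at a time. The sizes along a chain of recursive calls sum to $O(n)$. We have proved:

**Theorem 5.7.** *In general position, $V(S)$ can be computed deterministically in $O(n\log n)$ time and $O(n)$ space, even if some regions are empty.*

## 6. Handling degeneracies

We now allow any number of sites to tie at a point, and we use the full axiom (A1). In this setting we assume that the basic operation reports whether $s$ precedes, ties with or follows the sites of $e$ at each end of $e$, together with the sequence of outcomes along its interior. We also assume that it provides the diagram of any four sites. We perturb the system symbolically into general position.

**Sectors.** Suppose that the sites of a set $C$ tie at $v$. Choose a small disk $\Delta$ around $v$ that meets only bisectors through $v$ and contains no other crossing. These bisectors cross pairwise at $v$, so we may choose coordinates in which they are distinct diameters of the unit disk. The *sector* of $p\in C$ is the intersection of the half-disks $\Delta\cap D(p,q)$, $q\in C-p$.

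**Lemma 6.1.** *Every site of $C$ has a nonempty sector.*

*Proof.* If $p$ has none, then by Helly's theorem the half-disks given by three sites $a,b,c$ have no common point. Any two of them intersect. Fix $y\in\mathrm{VR}(p,\{p,a,b,c\})$. By (A1) there is a path $\alpha_a$ from $v$ to $y$ that begins with a radial segment and, except for $v$, lies in $\mathrm{VR}(p,\{p,b,c\})$. Define $\alpha_b$ and $\alpha_c$ in the same way. Name the sites so that the three initial segments are in counterclockwise order. They cut a smaller disk, which the paths otherwise avoid, into three wedges.

The paths $\alpha_b$ and $\alpha_c$ begin in $D(p,a)$ and $\alpha_a$ does not, so the wedge between $\alpha_b$ and $\alpha_c$ lies in $D(p,a)$. The closed curve $\alpha_b-\alpha_c$ avoids the connected unbounded set $D(a,p)$. Its winding number is therefore $0$ on the other two wedges and $1$ on this wedge. The same holds cyclically for $\alpha_c-\alpha_a$ and $\alpha_a-\alpha_b$. The sum of the three closed curves then has winding number $1$ on every wedge. But this sum is zero. ∎

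**The perturbation.** Number the sites. Let $C$ be a maximal set of at least four sites that tie at $v$, and let $s$ be its member with the highest number. Use polar coordinates $(\rho,\theta)$ in $\Delta$. Choose continuous functions $h_p(\theta)$, $p\in C$, such that $h_p<h_q$ exactly when $p$ precedes $q$. Inside $\Delta$, replace the value $h_s(\theta)$ by
$$h_s(\theta)+\frac{1-\rho}{\rho},$$
so that $s$ comes after the rest of $C$ at $v$. Comparisons with sites outside $C$ do not change.

The new part of $J(s,p)$ is the arc $\rho=1/(1+h_p-h_s)$ over the half-turn on which $h_p\ge h_s$. It has the same ends as the old diameter, and it crosses each remaining diameter once. Two new arcs $J(s,p)$ and $J(s,q)$ cross once, on the ray of $J(p,q)$ along which $s$ used to precede $p$ and $q$. Thus (A2)–(A4) still hold, and no new tie of four sites arises. Any three sites of $C$ still tie exactly once in $\Delta$.

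The diagram of a set $R$ changes only if $s\in R$ and $C\cap R$ is the set of first sites of $R$ at $v$. By Lemma 6.1, each of these sites has a sector. The sector of $s$ loses its tip. Every other site of $C\cap R$ receives a connected part of $\Delta$ that contains its old sector. So each region still meets $\Delta$ in a connected set, and nothing changes on the boundary of $\Delta$. Hence (A1) is preserved.

If $|C\cap R|\ge4$, the two neighbors of $s$ at $v$ share the tip of its sector, and a new edge between them cuts $s$ off from $v$. If $|C\cap R|\le3$, the graph is unchanged. We repeat this step, with smaller disks, until the system is in general position. Its diagrams $V^*(R)$ arise from the original ones by the following rule.

> At each vertex of degree at least four, cut off the face with the highest number by a new edge between its two neighbors. Repeat until all degrees are three.

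**Simulating the basic operation.** Let $e^*$ be an edge of $V^*(H)$, where $|H|\le4$, and let $s$ be a further site. From $V(H)$ and the rule, we know whether $e^*$ is a new edge or comes from an original edge $e$.

Consider an end of $e^*$, with sites $p,q,r$, that comes from the original vertex $v$. If $s$ does not tie with these sites at $v$, the outcome at this end is the original one. Otherwise, apply the rule to $V(\{p,q,r,s\})$. The site $s$ precedes $p,q,r$ at this end exactly when the vertex with its name does not survive.

The perturbation moves each tie point of three sites only within its small disk. So the sequence of outcomes along $e^*$ consists of the outcome at its first end, the original outcomes in the interior of $e$, and the outcome at its second end, with consecutive repetitions merged. For a new edge the middle part is absent. The perturbed basic operation thus takes constant time.

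We compute $V^*(S)$ by Theorem 5.7 and contract its new edges to obtain $V(S)$. Whether an edge is new can be read from the original diagram of the sites in its name. For merging, we first apply the rule to the two input diagrams, which takes $O(n\log n)$ time.

## 7. Conclusion

Theorems 4.4 and 5.7, together with Section 6, prove Theorem 1.1. Neither randomization nor an acyclic split is needed to construct an abstract Voronoi diagram in optimal time. The constants in our algorithm are very large, and it would be useful to have a practical algorithm with the same guarantee. We have also not treated the weaker forms of (A4) in [18, 20], which allow bisectors to overlap. Finally, when only $h$ regions are nonempty, we do not know whether $O(n\log h)$ basic operations suffice.
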